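\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.3in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\cH{\mathcal H}\def\Hm{\mathfrak H}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\om{\omega}\def\Om{\Omega}\def\La{\Lambda}\def\eps{\epsilon}
\def\d{{\rm d}}\def\dvol{{\rm dvol}}
\def\nm#1{\Vert #1\Vert}

\begin{document}
\title{Special Lagrangian fibrations of anticanonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
In this paper we show that the complement of a smooth or nodal anticanonical curve in a rational surface is fibred by special Lagrangian tori, for \emph{every} K\"ahler metric on the surface.

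The problem comes from Auroux's extension \cite{Aur07} of the Strominger--Yau--Zaslow conjecture \cite{SYZ96}. One starts from a compact K\"ahler manifold $(X,\om)$ and a holomorphic volume form $\Om$ with simple poles along an anticanonical divisor $D$. The mirror of $X$ should be built from a special Lagrangian fibration of $(X\setminus D,\om,\Om)$, together with the $\om$-areas of holomorphic discs which cross $D$. Auroux conjectured that for $\C P^2$ with the Fubini--Study form and a smooth cubic $D$ such a fibration exists, has a disc as its base, and generically has three nodal fibres \cite[Conj.~2.9]{Aur08}. He made a similar conjecture for rational elliptic surfaces \cite[Conj.~2.10]{Aur08}. He also predicted that in any dimension the fibres near $D$ are circle bundles over special Lagrangians in $D$ \cite[Conj.~5.1]{Aur09}.

The closest earlier work is by Collins, Jacob and Lin \cite{CJL21}. For del Pezzo and rational elliptic surfaces with $D$ smooth, they prove these statements with $\om$ replaced by the complete Ricci-flat form of Tian and Yau. That form has infinite volume and does not extend over $D$, and their argument uses hyperk\"ahler rotation. For nodal $D$, Bardwell-Evans, Cheung, Hong and Lin \cite{BCHL21} construct fibrations for K\"ahler forms specially adapted to a toric model. Further examples come from torus actions \cite{Gol01,Gro01,Aur07}. To our knowledge the problem for a prescribed K\"ahler form on $X$ has remained open, including the Fubini--Study case. Some condition along $D$ is needed: Yuan \cite{Yua26} recently found a K\"ahler form on $(\C^*)^2$ with no special Lagrangian fibration with compact fibres.

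Our strategy is taken from Englebert's work on Cayley fibrations \cite{Eng24}. He shows that a fibration survives a perturbation if its infinitesimal deformation vector fields, suitably weighted, stay uniformly independent as the fibres degenerate. Singular fibres of codimension two are then dealt with topologically. For us the degeneration is the collapse of the fibres onto $D$, and the perturbation is the passage from a product model $D\times\C$ to $X$. This gives our first result, which holds in all dimensions.

\begin{thm}\label{A}
Let $(X,\om)$ be a K\"ahler manifold and $\Om$ a holomorphic volume form on $X\setminus D$ with a simple pole along a smooth hypersurface $D$. Let $\La\subset D$ be a compact, connected, embedded special Lagrangian for the residue of $\Om$, over which the normal bundle of $D$ is topologically trivial. Then $X\setminus D$ contains a smooth $(b^1(\La)+1)$-dimensional family of embedded special Lagrangians $\La\times S^1$, which collapse onto the deformations of $\La$. If $\La$ is non-degenerate, they are the fibres of a smooth fibration covering $W\setminus D$, for a neighbourhood $W$ of $\La$ in $X$.
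\end{thm}

Non-degeneracy means that the deformations of $\La$ fibre $D$ to first order. In complex dimension two, a local fibration extends to a global one as long as its fibres cannot escape to infinity.

\begin{thm}\label{B}
Let $(Y,\om,\Om)$ be a connected almost Calabi--Yau surface and $A\in H_2(Y,\Z)$ a primitive class represented by an embedded special Lagrangian torus. Suppose that for every compact $Z\subset Y$, all such tori of class $A$ which meet $Z$ lie in a common compact set. Then $Y$ has a special Lagrangian fibration with fibre class $A$.
\end{thm}

The Ricci-flat prototype of this theorem is in \cite[\S5]{CJL21}. Without Ricci-flatness the fibres are only pseudoholomorphic, and we cannot use the theory of complex surfaces. We show instead that the singular fibres fill a set of codimension two, and then isolate them by an Euler characteristic count. Together with an analysis of the nodes of $D$, the two theorems give our main result.

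\begin{thm}\label{C}
Let $X$ be a smooth projective rational surface and $D\in|-K_X|$ a smooth elliptic curve or a cycle of rational curves. Let $\om$ be any K\"ahler form on $X$, and normalise the phase of $\Om$ as in Section~\ref{pairs}. Then there is a continuous map $\pi$ from $X$ onto a closed disc $\bar B$ with the following properties.
\begin{enumerate}
\item $\pi^{-1}(\partial\bar B)=D$. The boundary fibres are the special Lagrangian circles and the nodes of $D$.
\item Over the interior, $\pi$ is a special Lagrangian fibration of $(X\setminus D,\om,\Om)$ with finitely many singular fibres. Their Euler characteristics are positive and add up to $\chi(X\setminus D)$.
\item Every compact connected immersed special Lagrangian in $(X\setminus D,\om,\Om)$ lies in a fibre. In particular the fibration is unique.
\item For an open and dense set of K\"ahler forms $\om$, all singular fibres are nodal spheres.
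\end{enumerate}
\end{thm}

No positivity of $D$ is assumed, so this covers all the Looijenga pairs of \cite{GHK15}. It settles Auroux's two conjectures for the metrics for which they were posed:

\begin{cor}\label{D}
For every smooth cubic $D$ and every K\"ahler form on $\C P^2$, in particular the Fubini--Study form, $\C P^2\setminus D$ has a special Lagrangian fibration over the disc with exactly three singular fibres, all nodal. For every K\"ahler form on a rational elliptic surface, the complement of a smooth anticanonical fibre has a special Lagrangian fibration over the disc. Generically it has twelve nodal fibres.
\end{cor}

The method also applies when $D$ is empty.

\begin{thm}\label{E}
Let $(Y,\om,\Om)$ be a compact connected almost Calabi--Yau surface containing an embedded special Lagrangian torus of primitive class $A$. Then $(Y,\om',\Om)$ has a special Lagrangian fibration with fibre class $A$ for every K\"ahler form $\om'$ cohomologous to $\om$.
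\end{thm}

Note that we do not claim that $\pi$ is differentiable along its singular fibres. The global results rely on positivity of intersections, and so are limited to surfaces.

\subsubsection*{Notation}
Constants $C$ may change from line to line, but never depend on the collapsing parameter $t$. We write $\Hm^s$ for Hausdorff measure and $L^2_l$ for Sobolev spaces. A homology class is primitive if it is not $m$ times an integral class for any $m\ge2$.

\section{Preliminaries}
\subsection{Special Lagrangian Geometry}
An \textbf{almost Calabi--Yau manifold} $(Y,\om,\Om)$ is a K\"ahler manifold, with metric $g$, together with a nowhere vanishing holomorphic volume form. A submanifold $L$ of half the dimension is \textbf{special Lagrangian} if $\om|_L=0$ and $\Im\Om|_L=0$. We orient it so that $\Om|_L=f\,\dvol_L$ with $f>0$. For compact $L$ set
\[
\cH(L)=\{a\in\Om^1(L):\d a=0,\ \d^*(fa)=0\}\simeq H^1(L,\R).
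\]

\begin{thm}[{McLean \cite{McL98}; see \cite[\S2.2]{Joy03}, \cite[Prop.~2.5]{Aur07}}]\label{mclean}
Let $L$ be a compact immersed special Lagrangian. Its small special Lagrangian deformations form a manifold with tangent space $\cH(L)$, where a normal field $v$ corresponds to $\iota_v\om|_L$. This family persists, and varies continuously in $C^\infty$, under small changes of $(\om,\Om)$ for which $[\om|_L]$ and $[\Im\Om|_L]$ remain zero.
\end{thm}

We call an embedded $L$ \textbf{non-degenerate} if the evaluation $\cH(L)\to T_q^*L$ is an isomorphism for each $q\in L$. By the inverse function theorem its deformations then fibre a neighbourhood of $L$. They continue to cover a fixed neighbourhood when the structure changes slightly.

\begin{ex}\label{tori}
A circle is non-degenerate, since $\cH$ is spanned by $f^{-1}\dvol$. So is a two-torus. Indeed a non-zero $a\in\cH$ is locally $\d h$ with ${\rm div}(f\nabla h)=0$. Its zeros are therefore isolated and of negative index \cite{HW53}, while the indices add up to $\chi(T^2)=0$.
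\end{ex}

\subsection{Pseudoholomorphic curves}
Let $Y$ have complex dimension two, and define $f>0$ on $Y$ by $(f\om)^2=(\Re\Om)^2$. At each point $(f\om,\Re\Om,\Im\Om)$ is isomorphic to the standard hyperk\"ahler triple on $\C^2$. Hence the symplectic form $\Re\Om$ and the metric $fg$ define an almost complex structure $K$, for which
\[
\Theta=\Im\Om+if\om
\]
is a nowhere vanishing $(2,0)$-form. Thus $c_1(K)=0$, and the $K$-complex lines are exactly the special Lagrangian planes. This is well known; compare \cite{Don06}. In general $K$ is not integrable.

A \textbf{curve} is the image of a simple $K$-holomorphic map from a closed connected Riemann surface. A \textbf{cycle} is a finite sum $\sum m_iC_i$ of distinct curves with positive integer multiplicities. It is a closed current calibrated by $\Re\Om$ for the metric $fg$. We use three standard facts \cite{Gro85,MW95,Hum97,MS12}.
\begin{itemize}
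\item \textbf{Positivity.} Distinct curves meet in finitely many points, each of which contributes positively to the intersection number.
\item \textbf{Adjunction.} A curve $C$ with domain of genus $g(C)$ has $C^2=2g(C)-2+2\delta(C)$. Each critical point, and each pair of points with the same image, contributes a positive integer to $\delta(C)$, and nothing else contributes. A pair contributes $1$ only if it is a transverse double point.
\item \textbf{Compactness.} Let $K_k\to K$ smoothly, all compatible with $\Re\Om$. A sequence of $K_k$-holomorphic tori of class $A$ in a fixed compact set subconverges to a connected $K$-holomorphic cycle $F$ of class $A$, both as currents and in Hausdorff distance. For large $k$ the inclusion of the $k$-th torus is uniformly close to a continuous map into $F$.
\end{itemize}

We will also need an identity. Let $u:S^2\to Y$ be $K$-holomorphic, with linearised Cauchy--Riemann operator $D_u$. This has real index $4$. For a $(0,1)$-form $\eta$ with values in $u^*TY$, let $T\eta$ be the complex two-form
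\[
T\eta(v,v')=\Theta(\d u(v),\eta(v'))+\Theta(\eta(v),\d u(v')).
\]
Where $\d u\ne0$, the bundle map $T$ is onto, and its kernel consists of the $\eta$ tangent to $u$. For an arbitrary map $u$, the form $u^*\Theta$ is given by the same expression with $\partial u$ and $\bar\partial u$ in place of $\d u$ and $\eta$.

Now vary a holomorphic $u$ by a vector field $\xi$, and vary $\om$ by $\d\d^c\psi$. Let $\mathbf D(\xi,\psi)$ be the resulting variation of $\bar\partial u$, so that $\mathbf D(\xi,0)=D_u\xi$. Differentiating $u^*\Theta$ with Cartan's formula, and using $u^*\om=0$, gives
\begin{equation}\label{var}
T\mathbf D(\xi,\psi)=\d a'+if(\d a+u^*\d\d^c\psi),\qquad a=u^*(\iota_\xi\om),\quad a'=u^*(\iota_\xi\Im\Om).
\end{equation}

\subsection{Fibrations}
\begin{dfn}
A \textbf{special Lagrangian fibration} of an almost Calabi--Yau surface $Y$ is a proper continuous surjection $\pi:Y\to B$ to a topological surface, whose fibres are supports of connected cycles. We require that outside a closed discrete subset $B$ has a smooth structure for which $\pi$ is a submersion with torus fibres.
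\end{dfn}

The following facts will let us show that the set of singular fibres is small.
\begin{itemize}
\item[(F1)] For a $C^r$ map on an $N$-dimensional manifold with $N>2$, the image of the set of points of rank at most $2$ is $\Hm^{2+(N-2)/r}$-null \cite[3.4.3]{Fed69}.
\item[(F2)] If $Z\subset\R^2\times\R^2$ is $\Hm^3$-null, then $Z\cap(\{z\}\times\R^2)$ is $\Hm^1$-null, and hence totally disconnected, for almost every $z$ \cite[2.10.25]{Fed69}.
\item[(F3)] A closed $\Hm^3$-null subset of a four-manifold disconnects no connected open set, since it misses almost every line segment in a given direction in a chart. In particular loops can be homotoped off it.
\item[(F4)] A compact totally disconnected subset of $\R^2$ is covered by the interiors of finitely many disjoint closed topological discs of arbitrarily small diameter \cite[\S13]{Moi77}.
\end{itemize}

\subsection{Anticanonical pairs}\label{pairs}
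Suppose that $\Om$ has a simple pole along a smooth hypersurface $D$ with local equation $\sigma=0$. Write $\Om=-i\sigma^{-1}\d\sigma\wedge\eta$ with $\eta$ holomorphic. The \textbf{residue} $\Om_D=\eta|_D$ makes $(D,\om|_D,\Om_D)$ almost Calabi--Yau. The integral of $\Om$ over a small normal circle bundle of a closed oriented submanifold $\La\subset D$ of half the dimension is $2\pi\int_\La\Om_D$.

Let now $(X,D)$ be as in Theorem~\ref{C}, where we count an irreducible nodal curve as a cycle. Put $Y=X\setminus D$. The form $\Om$ is unique up to a constant. Choose an embedded circle $\gamma$ in the smooth locus of $D$ which is homologically non-trivial there, and normalise $\Om$ so that $\int_\gamma\Om_D>0$. Then $D$ is partitioned into \textbf{leaves} as follows.

If $D$ is smooth, the leaves are the closed geodesics of $|\Om_D|^2$ homologous to $\gamma$.

Suppose that $D$ is a cycle. Each component of its smooth locus is a copy of $\C^*$, on which $\Om_D$ is a constant multiple of $\d\log w$. Near a node choose holomorphic coordinates with $D=\{w_1w_2=0\}$ which restrict to such a coordinate $w$ on either branch. Then
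\begin{equation}\label{node}
\Om=-\kappa(w_1,w_2)\,\d\log w_1\wedge\d\log w_2,\qquad\kappa(0)\ne0,
\end{equation}
and $\Om_D$ has period $\pm2\pi\kappa(0)$ on both branches. As $D$ is connected, all these periods are real. The leaves are the circles $|w|={\rm const}$, which are special Lagrangian, together with the nodes.

In both cases the normal circle bundles over the circular leaves are isotopic in $Y$. Across a node this is because they are all isotopic to $\{|w_1|=|w_2|=r\}$. Let $A\in H_2(Y,\Z)$ be their class, oriented so that $\int_A\Om>0$. It maps to zero in $H_2(X,\Z)$.

The class $A$ is primitive. Indeed, some loop in $D$ crosses $\gamma$ transversely exactly once. This loop bounds in $X$, since $X$ is simply connected, and the resulting class in $H_2(X,D)$ has intersection number $\pm1$ with $A$.

\section{Stability of fibrations}
\subsection{Collapsing fibres}\label{collapse}
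In this section we prove Theorem~\ref{A}. Let $n=\dim_\C X$ and $\Om_D|_\La=f\,\dvol_\La$.

By the Lagrangian and symplectic neighbourhood theorems, we may identify a neighbourhood of $\La$ in $X$ with a neighbourhood of $\La\times\{0\}$ in $T^*\La\times\C$. In coordinates $(q,p,w)$ with $w=\rho e^{i\theta}$ we have
\[
D=\{w=0\},\qquad\om=\textstyle\sum\d p_a\wedge\d q_a+\rho\,\d\rho\wedge\d\theta.
\]
We can arrange that along $D$ the factor $\C$ is identified complex linearly with $TD^\perp$. A local holomorphic equation $\sigma$ of $D$ then has $\d\sigma=c\,\d w$ along $D$, where $c(q,p)\ne0$. Thus $\sigma/\rho$ is a smooth non-vanishing function of $(q,p,\rho,\theta)$, equal to $ce^{i\theta}$ at $\rho=0$. As $\sigma\Om$ is holomorphic, $\rho\,\Om$ is a smooth function of $(q,p,\rho,\theta)$ with values in $\La^nT^*X\otimes\C$, and
\begin{equation}\label{polar}
\rho\,\Om|_{\rho=0}=-ie^{-i\theta}\,\d w\wedge\Om_D.
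\end{equation}

\subsubsection*{The deformation operator}
Let $t>0$, let $b\in\cH=\cH(\La)$, and let $\varphi$ be a function on $\La\times S^1$. Consider the graph $\iota:\La\times S^1\to X\setminus D$ given by
\[
p=b+\d_\La\varphi,\qquad\tfrac12\rho^2=\tfrac12t^2+\partial_\theta\varphi.
\]
It is Lagrangian, because $p\,\d q+\frac12\rho^2\d\theta$ pulls back to a closed form. We collect the rescaled derivatives of $\varphi$ in
\[
j=j_t(b,\varphi)=(p,\nabla p,h,m,k),
\]
where $\nabla$ is the Levi-Civita connection of $\La$ and
\[
h=t^{-2}\partial_\theta\varphi,\qquad m=t^{-1}\d_\La\partial_\theta\varphi,\qquad k=t^{-2}\partial_\theta^2\varphi.
\]
Then $\rho=tR$ with $R=\sqrt{1+2h}$. So $\iota$ is a well-defined embedding whenever $t$ and $j$ are small. Define $G$ by $\iota^*\Im\Om=-Gf\,\d\theta\wedge\dvol_\La$.

\begin{lem}\label{G}
The value of $G$ at $(q,\theta)$ is a smooth function of $(q,\theta,t,j)$ up to and including $t=0$. It vanishes at $t=0$, $j=0$, and its linearisation in $j$ there is
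\[
\ell(j)=f^{-1}{\rm div}(fp)+k.
\]
Moreover $\int Gf\,\d\theta\wedge\dvol_\La=0$ for every graph $\iota$ as above.
\end{lem}
\begin{proof}
Let $v_1,\dots,v_{n-1}$ be an oriented orthonormal basis of $T_q\La$. Let $V_a$ be the tangent vector to $T^*\La$ with horizontal part $v_a$ and vertical part $\nabla_{v_a}p$. In $T(T^*\La)\oplus\C$ we have
\[
e_0:=t^{-1}\d\iota(\partial_\theta)=\big(m^{\rm vert},\,e^{i\theta}(k/R+iR)\big),\qquad
e_a:=\d\iota(v_a)=\big(V_a,\,e^{i\theta}m(v_a)/R\big).
\]
These vectors and their base point $(q,p,tR,\theta)$ depend smoothly on $(q,\theta,t,j)$. Hence so does
\[
\iota^*\Om(\partial_\theta,v_1,\dots,v_{n-1})=R^{-1}(\rho\,\Om)(e_0,\dots,e_{n-1}).
\]
By \eqref{polar}, at $t=0$ this equals
\[
(1-ik/R^2)\,\Om_D(V_1,\dots,V_{n-1})+O(|m|^2).
\]
The normal field of $\La\subset D$ corresponding to $p$ is $-Jp^\sharp$. By Cartan's formula, the linear part of $\Im\Om_D(V_1,\dots,V_{n-1})$ is therefore $-{\rm div}(fp)$. This gives the formula for $\ell$. The last claim holds because $\int\iota^*\Om=2\pi\int_\La\Om_D$ is real.
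\end{proof}

Fix $l>n/2+2$. Let $\nm{\cdot}$ be the $L^2_l$ norm for the \emph{fixed} product metric on $\La\times S^1$. From now on $\varphi$ has mean zero with respect to $f\,\d\theta\wedge\dvol_\La$, and we use the weighted norm
\[
\nm{\varphi}_t=\nm{j_t(0,\varphi)}.
\]
For each $t>0$ it is equivalent to the $L^2_{l+2}$ norm. Put $\Delta_f=f^{-1}{\rm div}f\nabla$ on $\La$. Since $b\in\cH$, we have
\[
\ell(j_t(b,\varphi))=P_t\varphi,\qquad P_t=\Delta_f+t^{-2}\partial_\theta^2.
\]

\begin{lem}\label{linear}
The operator $P_t$ is invertible on functions of mean zero, and $\nm{\varphi}_t\le C\nm{P_t\varphi}$.
\end{lem}
\begin{proof}
Expand $\varphi$ in joint eigenfunctions of $-\Delta_f$ and $-\partial_\theta^2$, with eigenvalues $\lambda\ge0$ and $\nu^2$, where $\nu\in\Z$. Then $-P_t$ acts by $\mu=\lambda+\nu^2/t^2$, which vanishes only on constants. By the elliptic estimates on $\La$, the norms of the five components of $j_t(0,\varphi)$ are bounded by constant multiples of the norms obtained by applying to $\varphi$ the multipliers
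\[
\sqrt\lambda,\qquad\lambda,\qquad|\nu|/t^2,\qquad\sqrt\lambda\,|\nu|/t,\qquad\nu^2/t^2.
\]
The last four are at most $\mu$. The first is at most $C\mu$, by the spectral gap of $\Delta_f$.
\end{proof}

Write $G=\ell(j)+Q(t,j)$. By Lemma~\ref{G} and the choice of $l$, the remainder $Q$ is a smooth map into $L^2_l$, defined for small $t\ge0$ and small $j\in L^2_l$. It satisfies
\begin{equation}\label{Q}
\nm{Q(t,0)}\le Ct,\qquad\nm{\partial_jQ(t,j)}_{\rm op}\le C(t+\nm j),\qquad\nm{\partial_tQ(t,j)}\le C.
\end{equation}
Choose $r>0$ small, and then $\eps$ much smaller than $r$. For $0<t<\eps$ and $|b|<\eps$, the map
\[
\varphi\longmapsto-P_t^{-1}Q(t,j_t(b,\varphi))
\]
sends the ball $\nm\varphi_t\le r$ to itself with Lipschitz constant at most $\frac12$. Its fixed point $\varphi_{t,b}$ defines a special Lagrangian $L_{t,b}$, and
\begin{equation}\label{size}
\nm{\varphi_{t,b}}_t\le C(t+|b|^2).
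\end{equation}
By elliptic regularity and the implicit function theorem, $\varphi_{t,b}$ is smooth in all variables for $t>0$.

We can run the same contraction at $t=0$ on functions independent of $\theta$, for which $h=m=k=0$. It yields functions $\varphi_b$ whose graphs $p=b+\d\varphi_b$ are the special Lagrangian deformations $\La_b$ of $\La$ in $D$. By \eqref{Q}, $\varphi_b$ solves the equation with parameter $t$ up to an error $O(t)$. Therefore
\begin{equation}\label{limit}
\nm{\varphi_{t,b}-\varphi_b}_t\le Ct.
\end{equation}
In particular $L_{t,b}$ lies within Hausdorff distance $Ct$ of $\La_b$.

\subsubsection*{Infinitesimal deformations}
Closeness to the model does not prevent the $L_{t,b}$ from meeting one another. As in \cite[\S3.2]{Eng24}, we have to bound their infinitesimal deformations, with a different weight for the one which changes the scale. Here the correct choice is $t\partial_t$.

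\begin{prop}\label{jacobi}
Let $\dot\varphi$ be either $t\partial_t\varphi_{t,b}$ or the derivative of $\varphi_{t,b}$ in a unit direction $\dot b\in\cH$. Then $\nm{\dot\varphi}_t\le C(t+|b|)$.
\end{prop}
\begin{proof}
The corresponding derivative of $j$ is $j_t(0,\dot\varphi)+j'$. In the first case $j'=(0,0,-2h,-m,-2k)$, and $\nm{j'}\le Ct$ by \eqref{limit}. In the second case $j'=j_t(\dot b,0)$, which is bounded and has $\ell(j')=0$. Differentiating $G=0$ gives
\[
P_t\dot\varphi+\partial_jQ\cdot j_t(0,\dot\varphi)=-\ell(j')-\partial_jQ\cdot j'-t\partial_tQ,
\]
where the last term occurs only in the first case. By \eqref{Q} and \eqref{size}, the right hand side has norm at most $C(t+|b|)$, and the second term on the left has norm at most $C\eps\nm{\dot\varphi}_t$. Now apply Lemma~\ref{linear}.
\end{proof}

Assume that $\La$ is non-degenerate. Fix $(q,\theta)$ and identify $T_q^*\La$ with $\cH$ by evaluation. Put $s=\log t$. The point of $L_{t,b}$ over $(q,\theta)$ has coordinates
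\[
(\log\rho,p)=(s,b)+E(s,b),\qquad E=\big(\tfrac12\log(1+2h),\ \d_\La\varphi_{t,b}\big).
\]
By \eqref{size}, Proposition~\ref{jacobi} and the Sobolev embedding theorem,
\[
|E|\le C(t+|b|^2),\qquad|{\rm D}E|\le C\eps\le\tfrac12
\]
on the convex set $\{s<\log\eps,\ |b|<\eps\}$, uniformly in $(q,\theta)$. Hence ${\rm id}+E$ is an injective local diffeomorphism.

Suppose $\rho>0$ and $|p|$ are small enough, and put $z=(\log\rho,p)$. Then the closed ball of radius $2|E(z)|$ around $z$ lies in our convex set, and $x\mapsto z-E(x)$ is a contraction of this ball. So $z$ lies in the image of ${\rm id}+E$. We have proved Theorem~\ref{A}, with the following more precise form of its last statement.

\begin{thm}[Stability of collapsing fibrations]\label{collar}
If $\La$ is non-degenerate, the $L_{t,b}$ are the fibres of a smooth fibration of an open set containing $W\setminus D$, for a neighbourhood $W$ of $\La$. The fibre through $(q,p,\rho e^{i\theta})\in W\setminus D$ has $t+|b|\le C(\rho+|p|)$.
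\end{thm}

\begin{rem}\label{param}
Suppose that $(\om,\Om)$ depends smoothly on a parameter in a compact interval, with $D$ fixed and $\La$ a fixed non-degenerate special Lagrangian. Moser's argument provides coordinates which depend smoothly on the parameter. So $W$ and all the constants can be chosen independently of it.
\end{rem}

\subsection{Singular fibres}
Let now $Y$ be an almost Calabi--Yau surface. We first list the possible fibres, following Kodaira's argument for elliptic surfaces.

\begin{lem}\label{types}
Let $F=\sum m_iC_i$ be a connected cycle of primitive class $A$, with $A^2=0$ and $A\cdot C_i\ge0$ for all $i$. Then $A\cdot C_i=0$ for all $i$, and $F$ is one of the following:
\begin{itemize}
\item[i)] an embedded torus;
\item[ii)] a \textbf{nodal sphere}, that is, an immersed sphere with one transverse double point;
\item[iii)] a \textbf{cuspidal sphere}, that is, an injectively mapped sphere with one critical point;
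\item[iv)] a union of embedded spheres of square $-2$, with the intersection matrix and multiplicities of an affine Dynkin diagram of type $A$, $D$ or $E$.
\end{itemize}
In all cases the support determines the multiplicities, and some $m_i$ equals $1$. In cases ii)--iv) the support has $b_1\le1$ and $\chi\ge1$.
\end{lem}
\begin{proof}
The first claim follows from $\sum m_i\,A\cdot C_i=0$. If there is only one component, then $m_1=1$ by primitivity. Adjunction gives $g+\delta=1$, which leaves i)--iii).

Otherwise we use $A\cdot C_i=0$ to write
\[
\Big(\sum x_im_iC_i\Big)^2=-\sum_{i<j}m_im_j(C_i\cdot C_j)(x_i-x_j)^2.
\]
As $F$ is connected, the intersection matrix is negative semi-definite, with kernel spanned by $(m_i)$. So $C_i^2<0$, and by adjunction $C_i$ is an embedded sphere of square $-2$. Such matrices are classified by the affine Dynkin diagrams. The $m_i$ are coprime, so they are the standard multiplicities, one of which is $1$. The diagram contains at most one cycle, which gives the bounds on $b_1$ and $\chi$.
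\end{proof}

Let $\mathcal R\subset Y$ be the union of all curves of genus zero. Theorem~\ref{mclean} shows that immersed spheres are rigid, but it says nothing about spheres with critical points. The next result covers both.

\begin{prop}\label{null}
We have $\Hm^3(\mathcal R)=0$.
\end{prop}
\begin{proof}
Let $u:S^2\to Y$ be simple and $K$-holomorphic, and let $\xi\in\ker D_u$. By \eqref{var} the one-forms $a$ and $a'$ are closed. The form $a'+ifa=u^*(\iota_\xi\Theta)$ has type $(1,0)$, so $a'=\pm f{*a}$. Writing $a=\d h$, we find $\d(f{*\d h})=0$, so $h$ is constant. Thus $a=a'=0$, and $\xi$ is tangent to $u$ wherever $\d u\ne0$. Consequently the linear map
\begin{equation}\label{ev}
\ker D_u\oplus T_zS^2\longrightarrow T_{u(z)}Y,\qquad(\xi,v)\longmapsto\xi(z)+\d u(v)
\end{equation}
has rank at most $2$ for a dense set of $z$, and hence for all $z$.

Let $M_d$ be the set of such $u$ with $\dim\ker D_u=d$. We view it as a subset of the Hilbert manifold $L^2_{d+2}(S^2,Y)$. Near $u\in M_d$, trivialise the bundle of $(0,1)$-forms and project the equation $\bar\partial u'=0$ to the image of $D_u$. This defines a $d$-dimensional submanifold $N$. It contains all nearby solutions $u'$, and $\ker D_{u'}\subset T_{u'}N$. For $u'\in M_d$ the two spaces are equal, by dimension.

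The evaluation map $N\times S^2\to Y$ is of class $C^d$. Along $(M_d\cap N)\times S^2$ its derivative is \eqref{ev}. By (F1) the image of $(M_d\cap N)\times S^2$ is $\Hm^3$-null. Countably many such $N$ cover each $M_d$.
\end{proof}

\subsection{Extension of fibrations}\label{extension}
We now prove Theorem~\ref{B}. Call an embedded special Lagrangian torus of class $A$ an \textbf{$A$-torus}. Its normal bundle is trivial, so $A^2=0$. By positivity, two $A$-tori are equal or disjoint, and $A\cdot C\ge0$ for every curve $C$. By Example~\ref{tori} the union $U$ of all $A$-tori is open, and is a smooth torus bundle over the set of $A$-tori.

Call a cycle a \textbf{fibre} if it is a limit of $A$-tori as in the compactness theorem. Lemma~\ref{types} applies to all fibres. Positivity also shows:
\begin{equation}\label{comp}
\text{a curve $C$ with $A\cdot C=0$ which meets a fibre is a component of that fibre.}
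\end{equation}
As fibres are connected, two fibres which meet are equal.

\begin{lem}\label{cover}
Every $y\in Y$ lies on a unique fibre $F_y$. If $y_k\to y$, then $F_{y_k}\to F_y$ as currents and in Hausdorff distance.
\end{lem}
\begin{proof}
By the hypothesis of Theorem~\ref{B} and compactness, the union of the fibres is $\bar U$. The closed set $\bar U\setminus U$ lies in $\mathcal R$, by Lemma~\ref{types}. Its complement is therefore connected, by Proposition~\ref{null} and (F3). The set $U$ is non-empty, open and closed in this complement. Hence $\bar U=Y$.

If $y_k\in U$, every subsequence of $F_{y_k}$ subconverges to a fibre through $y$, which has to be $F_y$. In general, approximate each $F_{y_k}$ by $A$-tori and take a diagonal sequence. This is legitimate because weak convergence is metrisable on currents of bounded mass in a compact set.
\end{proof}

Let $B$ be the set of fibres with the Hausdorff metric, and put $\pi(y)=F_y$. This map is continuous and proper. The set $S=B\setminus\pi(U)$ of singular fibres is closed.

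\begin{lem}\label{charts}
Every point of $B$ has an open neighbourhood $O$, homeomorphic to an open subset of $\R^2$, such that $\pi$ has a continuous section over $O$ and $S\cap O$ is totally disconnected.
\end{lem}
\begin{proof}
Given a fibre $F$, choose a smooth point of its support on a component of multiplicity one. Take coordinates $(z_1,z_2)\in\Delta\times\Delta$ around it, where $\Delta$ is a disc, such that $F=\{z_2=0\}$.

All fibres are calibrated by $\Re\Om$. So they are stationary, and their area measures converge whenever the currents do. By Allard's theorem \cite{All72}, after shrinking the chart, every fibre in a neighbourhood $O$ of $F$ meets $\Delta\times\Delta$ in a single graph over $\Delta\times\{0\}$, of small height. Thus for each $z_1$, the map $\pi$ restricts to a homeomorphism from an open subset of $\{z_1\}\times\Delta$ onto $O$. The points corresponding to $S$ lie in $\mathcal R$. Now choose $z_1$ as in (F2).
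\end{proof}

\begin{prop}\label{euler}
Let $E\subset O$ be a closed disc which meets $S$, with $\partial E\cap S=\emptyset$. Then $V=\pi^{-1}(E)$ has $\chi(V)\ge1$.
\end{prop}
\begin{proof}
The set $V$ is a compact, connected, oriented topological four-manifold with connected non-empty boundary. By (F3), $V'=\pi^{-1}(E\setminus S)$ is connected and $\pi_1(V')\to\pi_1(V)$ is onto. Now $V'$ is a torus bundle with a section, and this section extends over the disc $E$. Hence $\pi_1(L)\to\pi_1(V)$ is onto for every torus fibre $L\subset V$.

First take $L$ close to a singular fibre $F\subset V$. Its inclusion is homotopic in $V$ to a map into $F$, so $b_1(V)\le b_1(F)\le1$. Next take $L\subset\partial V$. This shows that $H^1(V)\to H^1(\partial V)$ is injective, so $H_3(V)\simeq H^1(V,\partial V)=0$. Finally $b_2(V)\ge1$, since $\int_L\Re\Om>0$. Therefore $\chi(V)=1-b_1+b_2\ge1$.
\end{proof}

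Each point of $S\cap O$ has a compact open neighbourhood in $S$. By (F4) it thus lies in a disc $E$ as in the proposition. Suppose that $E\cap S$ has at least $N$ points. Using (F4) again, cover $E\cap S$ by the interiors of disjoint discs $E_i$ inside $E$, each meeting $S$, and so small that there are at least $N$ of them. Over the rest of $E$ the map $\pi$ is a torus bundle. Therefore
\[
\chi(\pi^{-1}(E))=\sum_i\chi(\pi^{-1}(E_i))\ge N.
\]
It follows that $E\cap S$ is finite. So $S$ is discrete, and Theorem~\ref{B} is proved.

\begin{rem}\label{cech}
If $E$ contains just one singular fibre $F$, then $V$ deformation retracts onto the preimages of arbitrarily small discs around $F$. By continuity of \v Cech cohomology, $H^*(V,\Z)\simeq H^*(F,\Z)$.
\end{rem}

\section{Construction of the fibrations}
Until Section~\ref{compact}, let $(X,D)$, $Y$, $\Om$ and $A$ be as in Section~\ref{pairs}, and let $\om$ be any K\"ahler form on $X$.

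\subsection{Tori near the divisor}
At a node the two branches of $D$ need not be orthogonal. The local model then has only a circle of symmetries, but this is enough to fibre it by the method of \cite{Gol01,Gro01}.

\begin{ex}\label{corner}
Let $\om_0$ be the K\"ahler form of an arbitrary Hermitian norm $|\cdot|_0$ on $\C^2$. Let $\Om_0$ be a non-zero real multiple of $\d\log w_1\wedge\d\log w_2$. The tori
\[
\{|w|_0=c_1,\ |w_2/w_1|=c_2\},\qquad c_1,c_2>0,
\]
fibre $(\C^*)^2$. The angle map ${\rm Arg}=(\arg w_1,\arg w_2)$ sends each of them diffeomorphically to $T^2$. They are invariant under $w\mapsto e^{i\tau}w$ and lie in level sets of its moment map, so they are Lagrangian. Contracting $\Om_0$ with the generator of this action gives a real multiple of $i\,\d\log(w_2/w_1)$, which is real on each torus. Hence they are special Lagrangian.
\end{ex}

\begin{prop}\label{near}
Let $y_k\in Y$ converge to $y\in D$. Then for large $k$ the point $y_k$ lies on an $A$-torus $L_k$, and $L_k$ converges in Hausdorff distance to the leaf through $y$. If $y$ is a node, then ${\rm Arg}:L_k\to T^2$ is a diffeomorphism for large $k$.
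\end{prop}
\begin{proof}
At most one $A$-torus passes through any point. So it suffices to prove the claims along a subsequence of any given subsequence. If $y$ is a smooth point of $D$, apply Theorem~\ref{collar} and \eqref{size} to the leaf through $y$.

Let $y$ be a node, with coordinates as in \eqref{node}, and put $\lambda_k=|w(y_k)|$. Let $\delta_\lambda(w)=\lambda w$. On any fixed ball, the forms
\[
\om_\lambda=\lambda^{-2}\delta_\lambda^*\om,\qquad\Om_\lambda=-\kappa(\lambda w)\,\d\log w_1\wedge\d\log w_2
\]
depend smoothly on small $\lambda\ge0$. At $\lambda=0$ they are as in Example~\ref{corner}. We may assume that the points $\hat y_k=w(y_k)/\lambda_k$ converge to a unit vector $\hat y$.

Suppose first that $\hat y\in(\C^*)^2$, and consider the model torus through $\hat y$. On it $\om_\lambda$ is exact, and $\Om_\lambda$ has the real period $\pm4\pi^2\kappa(0)$. By Theorem~\ref{mclean} and non-degeneracy, $\hat y_k$ lies on a special Lagrangian torus for $(\om_{\lambda_k},\Om_{\lambda_k})$, and these tori converge smoothly to the model torus.

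Suppose next that $\hat y$ lies on an axis, say on the circle $\La=\{w_1=0,\ |w_2|=1\}$. By our choice of coordinates, $\La$ is special Lagrangian in the axis for every $\lambda$. By Theorem~\ref{collar} and Remark~\ref{param}, $\hat y_k$ lies on a torus $L_{t_k,b_k}$ for $(\om_{\lambda_k},\Om_{\lambda_k})$, with $t_k\to0$ and $b_k\to0$. By \eqref{size} the functions $(p,\rho)$ describing these tori tend to zero in $C^1(\La\times S^1)$. Recall that $w_1/\rho$ is smooth in $(q,p,\rho,\theta)$, and equals $ce^{i\theta}$ at $\rho=0$. So the angle maps converge in $C^1$ to
\[
(q,\theta)\longmapsto(\theta+\arg c(q,0),\ \arg w_2(q)),
\]
which is a diffeomorphism.

In both cases we apply $\delta_{\lambda_k}$. This gives a special Lagrangian torus through $y_k$, within distance $C\lambda_k$ of $y$, on which ${\rm Arg}$ is a diffeomorphism. It is thus isotopic to $\{|w_1|=|w_2|=r\}$, and has class $A$.
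\end{proof}

\subsection{The global fibration}
\begin{proof}[Proof of Theorem~\ref{C}, parts 1--3]
Proposition~\ref{near} shows that $A$-tori exist. It also shows that $A$-tori through points tending to $D$ eventually miss any given compact subset of $Y$. So Theorem~\ref{B} gives a fibration $\pi:Y\to B$. All fibres near $D$ are tori. Hence $S$ is compact, and therefore finite.

Let $\bar B$ be the set of all fibres and all leaves, with the Hausdorff metric of $X$. By Lemma~\ref{cover} and Proposition~\ref{near}, the natural map $\pi:X\to\bar B$ is continuous. We claim that $\bar B$ is a surface whose boundary is the set of leaves.

Near a circular leaf, put $L_{0,b}=\La_b$. By Theorem~\ref{collar} and \eqref{limit}, the map $(t,b)\mapsto L_{t,b}$ is a continuous injection of a small closed half-disc onto a neighbourhood of the leaf. Near a node, every fibre and every leaf meets the quadrant $\{w_1,w_2\in\R_{\ge0}\}$ exactly once, by Proposition~\ref{near}. So $\pi$ is a continuous injection of a small closed square in this quadrant onto a neighbourhood of the node. Both maps have compact domain, and so are homeomorphisms onto their images. This proves the claim.

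The fibres of $\pi$ are connected and $X$ is compact. Thus a connected covering of $\bar B$ pulls back to a connected covering of $X$. As $X$ is simply connected, so is $\bar B$. Hence $\bar B$ is a closed disc.

Outside small discs around the points of $S$, the map $Y\to B$ is a torus bundle. Remark~\ref{cech} now gives
\begin{equation}\label{count}
\chi(Y)=\sum_{F\in S}\chi(F),
\end{equation}
and each term is positive by Lemma~\ref{types}.

Finally, the image of a compact connected immersed special Lagrangian is a curve $C\subset Y$. It misses the $A$-tori close to $D$, so $A\cdot C=0$. By \eqref{comp} it lies in a fibre.
\end{proof}

\begin{ex}
If $X$ is toric and $D$ is its toric boundary, then $\chi(Y)=0$. So for every K\"ahler form on $X$, invariant or not, $(\C^*)^2$ has a special Lagrangian fibration without singular fibres. The form in \cite{Yua26} therefore does not extend to a K\"ahler form on any smooth toric compactification.
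\end{ex}

\subsection{Generic K\"ahler forms}
\begin{proof}[Proof of Theorem~\ref{C}, part 4]
Suppose that all singular fibres for $\om$ are nodal spheres. By \eqref{count} there are $\chi(Y)$ of them. Since $A$ vanishes in $H_2(X)$, Theorem~\ref{mclean} shows that they persist, as disjoint nodal spheres, for all nearby K\"ahler forms. They remain fibres by part 3 and Lemma~\ref{types}. Equation \eqref{count} leaves no room for other singular fibres. This proves openness.

For density, note that the K\"ahler cone is open in $H^2(X,\R)$, because $H^{2,0}(X)=0$. So we may first perturb $\om$ until it has non-zero integral on every non-zero class in $H_2(X,\Z)$. Then there are no Lagrangian spheres of square $-2$, which excludes case iv) of Lemma~\ref{types}. It remains to find arbitrarily small $\psi$ such that all simple spheres for $\om+\d\d^c\psi$ are immersed.

Let $\mathcal P$ be a separable Banach space which is continuously and densely embedded in $C^\infty(X)$. Consider a solution $(u,\psi)$ of $\bar\partial u=0$, with $u:S^2\to Y$ simple and $\psi\in\mathcal P$ small. We claim that the linearisation $\mathbf D$ has cokernel of dimension at most $2$.

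Let $\zeta$ annihilate the image of $\mathbf D$. It is smooth, as it lies in the kernel of $D_u^*$. By density it annihilates $\mathbf D(\xi,\dot\psi)$ for all smooth $\dot\psi$. For a vector field $v$ on $S^2$ we have $D_u(\d u(v))=\d u\circ\bar\partial v$, and $\bar\partial$ is surjective on $TS^2$. Hence $\zeta$ annihilates the tangential $(0,1)$-forms pointwise.

Let $\Sigma\subset S^2$ be the connected, cofinite set of non-critical points which share their image with no other point. Over $\Sigma$ the pairing with $\zeta$ factors through $T$. By \eqref{var} there are real functions $\alpha,\beta$ on $\Sigma$, which determine $\zeta$, such that
\[
\int_\Sigma\alpha\,\d a'+\beta\,(\d a+u^*\d\d^c\dot\psi)=0
\]
for all variations supported away from $S^2\setminus\Sigma$ and its image.

Take $\xi=0$, and let $\dot\psi$ vanish on $u(\Sigma)$ with arbitrary compactly supported normal derivative. As $u(\Sigma)$ is Lagrangian, $u^*\d^c\dot\psi$ is then an arbitrary compactly supported one-form. So $\beta$ is constant. Now take $\dot\psi=0$. By choosing $\xi$ we can make $a'$ any compactly supported one-form, so $\alpha$ is constant as well. This proves the claim.

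Near $(u,\psi)$, project the equation $\bar\partial u=0$ to the image of $\mathbf D$. This defines a Banach manifold containing all nearby solutions. Its projection to $\mathcal P$ is Fredholm, of index at most $4+2=6$. Countably many such manifolds contain all the solutions. By the Sard--Smale theorem their projections have arbitrarily small common regular values $\psi$. For such a $\psi$, every simple sphere has $\dim\ker D_u\le6$.

On the other hand, $\d u$ is a holomorphic section for the holomorphic structure defined by the complex linear part of $D_u$ \cite{IS99}. Suppose that $\d u(z_0)=0$. Then $\d u(v)$ is a smooth element of $\ker D_u$ for every meromorphic vector field $v$ with at most a simple pole at $z_0$ and no other pole. These $v$ form a space of real dimension $8$, a contradiction. So $u$ is immersed, and case iii) does not occur.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
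For a rational elliptic surface $\chi(Y)=12$, and the claim follows from Theorem~\ref{C}.

For $\C P^2$ we have $\chi(Y)=3$ and $H_1(Y,\Z)=\Z/3$. There are no classes of square $-2$, so every singular fibre is nodal or cuspidal. The group $\pi_1(B\setminus S)$ is generated by conjugates of small loops around the points of $S$. By Lemma~\ref{charts} these loops lift to contractible loops in $Y$. As in Proposition~\ref{euler}, it follows that $H_1(L,\Z)\to H_1(Y,\Z)$ is onto for every torus fibre $L$.

A cuspidal fibre is homeomorphic to $S^2$. By Remark~\ref{cech} it has a neighbourhood $V$ with $H_1(V,\Z)=0$, and $V$ contains torus fibres. This would force $H_1(Y,\Z)=0$. Hence all singular fibres are nodal, and by \eqref{count} there are three of them.
\end{proof}

\subsection{Compact surfaces}\label{compact}
\begin{proof}[Proof of Theorem~\ref{E}]
Put $\om_s=(1-s)\om+s\om'$. Let $I\subset[0,1]$ be the set of $s$ for which $(Y,\om_s,\Om)$ contains an $A$-torus. By Theorem~\ref{B} there is a fibration for each $s\in I$. The set $I$ contains $0$, and it is open by Theorem~\ref{mclean}. We show that it is closed.

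Let $s_k\in I$ converge to $s$. By Proposition~\ref{null} we can choose a point $y$ which lies on no curve of genus zero for $\om_s$. There are $A$-tori for $\om_{s_k}$ through points $y_k\to y$. They subconverge to a connected cycle $F=\sum m_iC_i$ of class $A$ which contains $y$.

If $C_i^2\ge0$, then $A\cdot C_i=F\cdot C_i\ge0$ by positivity. If $C_i^2<0$, then $C_i$ is an embedded sphere by adjunction. By Theorem~\ref{mclean} it persists for $\om_{s_k}$ when $k$ is large, and so again $A\cdot C_i\ge0$. Thus Lemma~\ref{types} applies to $F$. By the choice of $y$, it is an embedded torus. Hence $s\in I$, and $I=[0,1]$.
\end{proof}

\end{document}
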